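\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Bun}{\operatorname{Bun}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\dd}{\mathsf{d}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\eps}{\varepsilon}

\newtheorem{thr}{Theorem}[section]
\newtheorem{lem}[thr]{Lemma}
\newtheorem{prop}[thr]{Proposition}
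\theoremstyle{remark}
\newtheorem{rem}[thr]{Remark}

\title{A trace formula for Hecke operators on curves over local fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The analytic Langlands correspondence of Etingof, Frenkel and Kazhdan concerns Hecke operators on half-densities on the moduli space of parabolic $G$-bundles on a curve over a local field. Kontsevich conjectured that averages of these operators over sufficiently many points are Hilbert--Schmidt. We prove this for every split simple group, every genus and every local field of characteristic zero. In fact no averaging is needed: any sufficiently long product of Hecke operators is of trace class. We also compute the trace. It is a convergent integral of the volumes of the fibers of the multiplicative Hitchin fibration.
\end{abstract}

\section{Introduction}

Hecke operators for curves over local fields were introduced in \cite{EFK2}, following \cite{BK}, \cite{Ko}. Their joint spectrum is the subject of the analytic Langlands correspondence \cite{EFK1}, \cite{EFK2}, \cite{EFK3}, \cite{EFK4}. For curves over finite fields the basic tool for studying such a spectrum is the trace formula. Our aim is to establish a trace formula over local fields.

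Let $X$ be a curve of genus $g$ over a local field $F$ of characteristic zero, and let $S\subset X(F)$ be a finite set with $2g-2+|S|>0$. Let $G$ be a split adjoint simple group. To a divisor $D=\sum\lambda_x x$ on $X\setminus S$ whose coefficients are dominant coweights one attaches an operator $H_D$. It acts on half-densities on the moduli space of $G$-bundles with Borel reductions at $S$, and it is the product of the Hecke operators $H_{\lambda_x}(x)$ when the points are rational. We write $|D|$ for the number of fundamental coweights in $D$, counted with multiplicity.

The operators $H_D$ are conjectured in \cite{EFK2} to be compact. This is proved for $\PGL_2$ on $\mathbb{P}^1$ in \cite{EFK3} (see \cite{KW} for wild ramification), and by Klyuev \cite{Kl} for $\PGL_2(\C)$ in genus one. Compactness gives no rate of decay for the eigenvalues, so it does not allow one to take traces. A further conjecture of Kontsevich, recorded in \cite[\S1.2]{EFK2}, says that averages of Hecke operators over sufficiently many points are Hilbert--Schmidt. We know of no earlier proof of it in higher genus or higher rank.

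We prove Kontsevich's conjecture in a stronger form (Theorem~\ref{ThrMain}). Put $N=C_G(g+|S|)^3$, where $C_G$ is a large constant depending only on $G$. Then $H_D$ itself is Hilbert--Schmidt as soon as $|D|\ge N$. If $D$ is a sum of two such divisors, then $H_D$ is of trace class and
\begin{equation}\label{EqTrace}
\Tr H_D=\frac1{|\Gamma(F)|}\sum_\tau\int_{A_\tau(F)}\vol\big(M_{\tau,a}(F)\big)\prod_{t\in S}|\Delta(a(t))|_F^{-1/2}\,da .
\end{equation}
Here $\Gamma$ is the center of the simply connected cover of $G$, the sum is finite, $A_\tau$ is a vector space of characteristic polynomials, and $\Delta$ is the discriminant. The variety $M_{\tau,a}$ parametrizes stable bundles with a meromorphic automorphism whose characteristic polynomial is $a$. Its components are \'etale over a Prym variety, and $\vol$ is induced by a translation-invariant form. We do not treat positive characteristic, and we do not claim that $N$ is optimal.

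The paper is organized in the following way.

After fixing definitions, we compute the trace as an integral that may be infinite. We start from the idea used in \cite{Kl} and \cite{EFK3}: replace a Hecke operator by a high power, for which chains of modifications give a dominant map. In those papers the target of this map is a group, and a theorem of Harish-Chandra then gives compactness. We take the target to be the square of the moduli space. The power then has a kernel, and its trace is the volume of the variety of closed chains. This variety is the multiplicative Hitchin system of \cite{HM}, \cite{FN}. Its relation to the trace formula over finite fields is the subject of \cite{FN}.

Next we prove that the volume is finite when $F=\C$. This is the main step. It replaces Harish-Chandra's theorem and is modelled on his bound for characters \cite{HC}, in which a singularity $|\Delta|_F^{-1/2}$ disappears on passing to the maximal torus. We compare the volume of the Prym variety with pullbacks of Haar measures on tori.

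Finally, resolution of singularities carries the finiteness from $\C$ to every local field of characteristic zero, and we deduce the properties of $H_D$.

\section{Main definitions}

We fix a Haar measure on $F$ and denote the normalized absolute value by $|\cdot|_F$. The curve $X$ is smooth, projective and geometrically connected. Let $G^{sc}$ be the simply connected cover of $G$, with center $\Gamma$, split maximal torus $T$, Weyl group $W$, simple roots $\alpha_j$ and fundamental weights $\omega_j$, $1\le j\le r$. We identify $\fg$ and $\ft$ with their duals using the Killing form.

The stack $\Bun$ of parabolic $G$-bundles has a dense open substack $Y$ that is a smooth variety of stable bundles without automorphisms \cite[\S1.1]{EFK2}. The Hilbert space $L^2(Y(F))$ of half-densities does not change when $Y$ is shrunk. So we may assume that line subbundles of $\operatorname{ad}E$ have degree at most $1$ for $E\in Y$. Indeed, a generic bundle is semistable if $g\ge1$ and has $H^1(\operatorname{ad}E)=0$ if $g=0$.

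Let $D=\sum\lambda_xx$ be Galois-invariant and let $U=X\setminus\supp D$. Put $|D|=\sum_{x,j}\langle\alpha_j,\lambda_x\rangle$ and $D^*=\sum(-w_0\lambda_x)x$. A \emph{modification of type $D$} is an isomorphism of parabolic bundles $\phi\colon E|_U\to E'|_U$ that lies in $G[[z]]z^{-\lambda_x}G[[z]]$ at each $x$. The modifications of a given $E$ form a smooth irreducible variety $\Gr_D$. The triples $(E,E',\phi)$ form the Hecke correspondence $Z_D$, with projections $\pi_1,\pi_2$ to $\Bun$. Put
\[
\fa=\operatorname{ad}E,\qquad \fa'=\Ad\phi^{-1}(\operatorname{ad}E'),\qquad \fc=\fa\cap\fa',\qquad\text{so that}\quad\fc^*=\fa+\fa'.
\]
The subscript $S$ denotes the subsheaf of sections that preserve the Borel reductions. The tangent spaces of $\Bun$ and $Z_D$ are $H^1(\fa_S)$ and $H^1(\fc_S)$. By the Mayer--Vietoris sequence, the fiber of $Z_D\to\Bun\times\Bun$ has tangent space $H^0(\fa_S+\fa'_S)$, and this map is smooth where $H^1(\fa_S+\fa_S')=0$.

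Write $\dd(\mathcal F)=\det H^0(\mathcal F)\otimes\det H^1(\mathcal F)^{-1}$. Then $K_{\Bun}=\dd(\fa_S)$ and $K_{Z_D}=\dd(\fc_S)$. Fix a rational $1$-form $\eta$ with neither zeros nor poles on the divisors under discussion. The pairing $\sum_x\operatorname{Res}_x(u,u')\eta$ between $\fa/\fc$ and $\fa'/\fc$ is perfect, so its determinant gives an isomorphism
\begin{equation}\label{EqIso}
K_{Z_D}^2\cong\pi_1^*K_{\Bun}\otimes\pi_2^*K_{\Bun}.
\end{equation}
Invertible functions on $Z_D$ are locally constant, so \eqref{EqIso} differs from the isomorphism of \cite[Theorem 1.1]{EFK2} only in normalization. The Hecke operator is defined by
\[
(H_Df,f')=\int_{Z_D(F)}\pi_2^*f\cdot\overline{\pi_1^*f'} .
\]
For now it acts on nonnegative measurable half-densities, with the value $+\infty$ allowed. Its transpose is $H_{D^*}$.

A modification of type $D_1+D_2$ factors uniquely as $E\to E'\to E''$, with factors of types $D_1$ and $D_2$. Such pairs of modifications form a dense open subset of all pairs. For them $\fa\cap\fa''\subset\fa'$, and one sees on root spaces that \eqref{EqIso} is multiplicative. Hence $H_{D_1}H_{D_2}=H_{D_1+D_2}$, as in \cite{BK}.

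We now define characteristic polynomials. Let $\chi=(\chi_1,\dots,\chi_r)\colon G^{sc}\to\mathbb A^r=T/W$ be the map given by the fundamental characters. We use three results of Steinberg \cite{St}. The map $\chi$ is smooth exactly at the regular elements. The irregular elements have codimension $3$. The Jacobian of $\chi|_T$ in the basis of simple coroots is $\pm\delta$, where $\delta(y)=\prod_{\alpha>0}(y^{\alpha/2}-y^{-\alpha/2})$. Put $\Delta=\delta^2$. It defines reduced divisors in $T/W$ and in $G$.

Suppose that $E'=E$. The lifts of $\phi$ to $G^{sc}$ form a $\Gamma$-torsor $\tau$ on $U$. Its local monodromy is determined by $D$, so finitely many $\tau$ occur. The torsor $\tau$ and the character $\omega_j|_\Gamma$ give a flat line bundle on $U$. Extend it to a line bundle $L_j$ on $X$ by allowing growth $z^{-\langle\omega_j,\lambda_x\rangle}$ at $x$. Put
\[
d_j=\deg L_j=\sum_x\langle\omega_j,\lambda_x\rangle,\qquad V=\bigoplus_jL_j,\qquad A_\tau=H^0(V).
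\]
Then $a=\chi(\phi)$ lies in $A_\tau$, and $\Delta(a)$ is a section of $\bigotimes L_j^2$. Since $G$ is simple, $d=\min_jd_j$ is at least $c_G|D|$ for some $c_G>0$. For example, if $G=\PGL_2$, then $\tau$ is a square root $L$ of $\mathcal O(D)$, the eigenvalues of $\phi$ satisfy $y^2-ay+1=0$, and $\Delta=a^2-4$.

\section{Computation of the trace}

\subsection{General considerations}

Let $M_D$ be the scheme of pairs $(E,\phi)$, where $E\in Y$ and $\phi\colon E\to E$ is a modification of type $D$. It is the preimage in $Z_D$ of the diagonal of $Y\times Y$. Where the intersection is transversal, we have $K_{M_D}=K_{Z_D}\otimes K_Y^{-1}$. So \eqref{EqIso} gives there a nowhere vanishing section $\Omega$ of $K_{M_D}^2$, and hence a measure $|\Omega|_F^{1/2}$ on the $F$-points. We will show that the trace of $H_D$ is the total mass of this measure. Geometric statements below are checked over $\overline F$.

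\subsection{Long chains of modifications}

Call a modification \emph{free} if $H^0(\fc\otimes K_X(S+2p))=0$ for all $p\in X$. By Serre duality, a free modification has $H^1(\fa_S+\fa'_S)=0$, and the global sections of $\fa_S+\fa'_S$ generate its $1$-jets at every point.

\begin{lem}\label{LemFree}
There is a number $n_0$, bounded by a constant depending on $G$ times $g+|S|$, such that for $E\in Y$ the non-free modifications have codimension at least $(|D|-n_0)/7$ in $\Gr_D$.
\end{lem}

\begin{proof}
The variety $\Gr_D$ is open in the space of chains of $|D|$ modifications by fundamental coweights. This space is a tower of fibrations with irreducible fibers.

Fix $p$ and a nonzero $\theta\in H^0(\fa\otimes K_X(S+2p))$. Along a chain, follow the sum of the orders of $\theta$ at the points of $\supp D$. Initially it is at most $2g+1+|S|$. Each step raises it by at most $6$, the largest coefficient of a highest root. A generic step lowers it by at least $1$. Indeed, $\fg$ is irreducible, so a generic conjugate of the leading coefficient of $\theta$ has nonzero components in the highest and lowest root spaces.

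If $\theta$ is a section of $\fc\otimes K_X(S+2p)$, the final sum is at least $-2$. So at least $(|D|-2g-3-|S|)/7$ steps are not generic, and each of them imposes one condition. Finally, the pairs $(p,\theta)$ form a family of dimension $O(g+|S|)$.
\end{proof}

From now on $N$ is so large that $(N-n_0)/7>\dim Y$, and that $d>2g$ whenever $|D|\ge N$. If $|D|\ge N$, then $Z_D\to\Bun\times\Bun$ is smooth on a dense open subset. Integration along its fibers shows that $H_D$ has a measurable kernel $\cK_D\ge0$.

\begin{prop}\label{PropClosed}
Let $D=D_1+D_2$ with $|D_1|,|D_2|\ge N$. Then free pairs are dense in $M_D$, and
\[
\int_{Y(F)\times Y(F)}\cK_{D_1}(E,E')\,\cK_{D_2}(E',E)=\int_{M_D(F)}|\Omega|_F^{1/2}.
\]
\end{prop}

\begin{proof}
Let $\widetilde M$ be the scheme of closed chains $\psi_1\colon E\to E'$, $\psi_2\colon E'\to E$ of types $D_1,D_2$ with $E\in Y$. It contains $M_D$ as an open subset. It is locally cut out by $\dim Y$ equations in the space of all chains, so its components have dimension at least $\dim\Gr_{D_1}+\dim\Gr_{D_2}$.

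For fixed $(E,\psi_1)$, the scheme of all $\psi_2$ has tangent space $H^0(\fa_S+\fa'_S)$, where the sheaves are formed using $\psi_2^{-1}$. This space has dimension at most $\dim\Gr_{D_2}$, because $H^0(\fa_S)=0$ and $(\fa_S+\fa_S')/\fa_S$ has length $\dim\Gr_{D_2}$. By Lemma~\ref{LemFree}, the locus where $\psi_1$ is not free is therefore too small to contain a component. The same holds for $\psi_2$.

So both modifications are free on a dense open subset of $\widetilde M$. There the map to $\Bun\times\Bun$ is smooth, and $E'\in Y$ generically. Moreover, $\psi_2$ can be deformed with $E,E',\psi_1$ fixed so that the partial flags it defines in the fibers $E'_x$ become generic. Then $\psi_2\psi_1$ has type $D$. It is free, since its sheaf $\fc$ is contained in that of $\psi_1$. Hence free pairs of $M_D$ are dense in $\widetilde M$.

The equality now follows from Tonelli's theorem and the multiplicativity of \eqref{EqIso}.
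\end{proof}

For the rest of the section $D$ is as in Proposition~\ref{PropClosed}. Call $(E,\phi)\in M_D$ \emph{generic} if the following hold.
\begin{enumerate}
\item The element $\phi(p)$ is regular for all $p\in U$. The function $\Delta(\phi)$ has only simple zeros on $U$, and none on $S$.
\item At each $x\in\supp D$, the modification $\phi$ is conjugate under $G[[z]]$ to $z^{-\lambda_x}\gamma$. Here $\gamma$ is a formal arc in the maximal torus of $G$, with $\gamma(0)^\alpha\ne1$ for all roots $\alpha$ orthogonal to $\lambda_x$.
\end{enumerate}

\begin{lem}
The pairs in a dense open subset of $M_D$ are generic.
\end{lem}

\begin{proof}
Fix $E$ and vary $\phi$ near a free pair. The map sending $\phi$ to its $1$-jet at any given point is smooth. For $p\in U\setminus S$, the jets that are irregular or on which $\Delta$ vanishes to second order have codimension $2$. So a general $\phi$ avoids them for all $p$. At $p\in S$, the value $\phi(p)$ is a general element of the Borel subgroup. This gives (1).

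Let $\mathbf G_n\subset G[[z]]$ be the $n$-th congruence subgroup. At $x$, the class of $\phi$ is a general point of $\mathbf G_1\backslash G[[z]]z^{-\lambda_x}G[[z]]/\mathbf G_1$, whose tangent space is $\fc^*/z\fc^*$. For $\phi_0=z^{-\lambda_x}\gamma$ as in (2), inspection of root spaces gives
\[
\fc^*=(1-\Ad\phi_0^{-1})\fg[[z]]+\ft[[z]].
\]
Hence the conjugates of such $\phi_0$ are dense in the double quotient. The same equality shows that an element of $\mathbf G_n\phi_0\mathbf G_n$ can be conjugated by $\mathbf G_n$ into $\mathbf G_{n+1}\phi_0'\mathbf G_{n+1}$, where $\phi_0'$ is obtained by changing $\gamma$ in order $n$. Passing to the limit gives (2).
\end{proof}

\subsection{Change of variable $a=\chi(\phi)$}

For a generic pair we have an exact sequence
\begin{equation}\label{EqFour}
0\to V^*\to\fa\xrightarrow{\ 1-\Ad\phi^{-1}\ }\fc^*\xrightarrow{\ d\chi\ }V\to0,
\end{equation}
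in which the first map is the transpose of $d\chi$. On $U$ exactness follows from the regularity of $\phi$. At $x$, the middle map is an isomorphism on root spaces. Also $d\chi$ identifies $\ft[[z]]$ with the sections of $V$, because $\delta(\phi)$ has a pole of order exactly $\sum_j\langle\omega_j,\lambda_x\rangle$.

Deformations of $(E,\phi)$ are governed by the complex $\fa_S\to\fa_S+\fa'_S$. It is quasi-isomorphic to the middle of \eqref{EqFour}, since $\Delta\neq0$ on $S$. As $H^1(V)=0$, we get
\begin{equation}\label{EqTangent}
0\to H^1(V^*)\to T_{(E,\phi)}M_D\to H^0(V)\to0 .
\end{equation}
Let $M_\tau$ be the variety of generic pairs, in the open subset above, together with an identification of their torsor of lifts with $\tau$. By \eqref{EqTangent} the map $M_\tau\to A_\tau$ is smooth. Its fiber $M_{\tau,a}$ has trivial tangent bundle with fiber $H^1(V^*)$.

We normalize measures as follows. For a vector bundle $\mathcal F$, Serre duality and multiplication by $\eta$ give an isomorphism
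\[
\epsilon_{\mathcal F}\colon\ \dd(\mathcal F^*)\cong\dd(\mathcal F\otimes K_X)\cong\dd(\mathcal F)\otimes\bigotimes_p(\det\mathcal F_p)^{\operatorname{ord}_p\eta}.
\]
Here we use $\dd(K_X)\cong\dd(\mathcal O)$, and we ignore signs throughout. The maps $\epsilon_{\mathcal F}$ are multiplicative in exact sequences. Trivialize $(\det V)^2$ on $U$ by
\[
\mathbf v=(\mathbf e_1\wedge\dots\wedge \mathbf e_r)^2\big/\det\big((\alpha_i^\vee,\alpha_j^\vee)\big),
\]
where $\mathbf e_j$ are the frames given by any local trivialization of $\tau$. Then $\epsilon_{V^*}/\epsilon_V$ becomes a generator $\Omega_V$ of $(\dd(V^*)/\dd(V))^2$. Write $|\Omega_V|_F^{1/2}$ as the product of a Haar measure $da$ on $A_\tau$ and a Haar measure on $H^1(V^*)$. The latter defines the measure $\vol$ on $M_{\tau,a}(F)$.

\begin{thr}\label{ThrVolume}
The integral $\int_{M_D(F)}|\Omega|_F^{1/2}$ equals the right-hand side of \eqref{EqTrace}.
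\end{thr}

\begin{proof}
Up to a set of measure zero, $M_D(F)=\bigsqcup_\tau M_\tau(F)/\Gamma(F)$, and the action is free. So it suffices to prove that $\Omega=\pm\Omega_V\prod_{t\in S}\Delta(a(t))^{-1}$.

First omit the subscripts $S$. Then $\Omega$ is the generator of
\[
\dd(\fc)^2/\big(\dd(\fa)\dd(\fa')\big)=\dd(\fc)/\dd(\fc^*)
\]
given by the residue pairing. By the compatibility of Serre duality with the sequence $0\to\fc\to\fa\to\fa/\fc\to0$, this generator is $\epsilon_\fc/\epsilon_\fa$.

The dual of \eqref{EqFour} is the sequence $0\to V^*\to\fc\to\fa\to V\to0$ with middle map $1-\Ad\phi$. It maps to \eqref{EqFour} by $-\Ad\phi\colon\fc\to\fa$ and the inclusion $\fa\subset\fc^*$. This is a quasi-isomorphism of the middle parts, and it induces the identification $\dd(\fa')\cong\dd(\fa)$ used to define $\Omega$. So multiplicativity gives $\epsilon_\fc/\epsilon_\fa=\epsilon_{V^*}/\epsilon_V$, provided $(\det V)^2$ is trivialized on $U$ by this sequence. That trivialization is $\pm\mathbf v$. Indeed, at a regular semisimple element the composite $V^*\to\ft\to V$ has determinant $\Delta/\det((\alpha_i^\vee,\alpha_j^\vee))$, while $1-\Ad\phi$ has determinant $\pm\Delta$ on $\fg/\ft$.

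Now restore the subscripts. At $t\in S$ let $\phi_t$ be the action of $\phi$ on the fiber of $\fa/\fa_S$. The identification $\dd(\fa'_S)\cong\dd(\fa_S)$ contributes $\det\phi_t$. The quasi-isomorphism used in \eqref{EqTangent} contributes $\det(1-\phi_t)^{-2}$. Their product is $\Delta(a(t))^{-1}$.
\end{proof}

Now let $F=\C$. For $p\in U$ choose $y=y(p)\in T$ with $\chi(y)=a(p)$. For $b\in V_p$ define $\sigma(b)\in\ft$ by $d\chi_y(\sigma(b))=b$. Let $\cG(a)$ be the Gram determinant, in a fixed basis, of the form $\beta\mapsto\int_X|\sigma(\beta)|^2$ on $H^0(V\otimes K_X)$.

\begin{lem}\label{LemPrym}
There is a constant $C$ such that $\vol(M_{\tau,a}(\C))\le C\cG(a)$ on a dense Zariski open subset of $A_\tau$.
\end{lem}

\begin{proof}
We use the standard abelianization, as in \cite{DG}. The pairs $(p,y)$ form an open part of a smooth projective $W$-cover $\pi\colon\widetilde X_a\to X$. Since $\phi$ is regular, $\pi^*E$ has a unique Borel reduction on which $\phi$ acts with eigenvalue $y$. The associated torus bundle gives a map from $M_{\tau,a}$ to the moduli space of torus bundles on $\widetilde X_a$.

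The $d\chi_j$ form a basis of the $W$-invariant $1$-forms on $T$, so $V^*=\pi_*(\ft\otimes\mathcal O)^W$. The differential of our map is the resulting isomorphism $H^1(V^*)\cong H^1(\widetilde X_a,\ft\otimes\mathcal O)^W$. Hence each component of $M_{\tau,a}$ is \'etale over a translate of the Prym variety with this tangent space. The number of components and the degrees are constant on a dense open subset of $A_\tau$.

The dual isomorphism sends $\beta$ to the holomorphic form $\sigma(\beta)$ on $\widetilde X_a$, up to the factor $|W|$. By the Riemann bilinear relations, the volume of the Prym variety is $\cG(a)$ times a constant determined by the intersection form on its lattice. This constant is locally constant in $a$.
\end{proof}

\section{Convergence of the integral}

In this section $F=\C$, and $|\cdot|$ is the usual modulus. We fix $\tau$ and write $A=A_\tau$. Put
\[
\Phi(a)=\cG(a)\prod_{t\in S}|\Delta(a(t))|^{-1}.
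\]

\begin{thr}\label{ThrConv}
If $d\ge C'_G(g+|S|)^3$, where $C'_G$ depends only on $G$, then $\int_A\Phi(a)\,da<\infty$. The bound is locally uniform as the points of $D$ move in $X\setminus S$, collisions allowed.
\end{thr}

We write $\lesssim$ for an inequality up to a constant independent of $a$ and of the parameter $\Lambda$ below, and $\asymp$ for a two-sided one. These constants, and exponents denoted by $C$, may depend on $X$ and $|D|$. When the points of $D$ move in a small neighborhood of a given configuration, all the auxiliary objects below vary in compact families. So the constants are uniform, and we will not mention this again.

\subsection{Four metrics on $V$}

Fix an area form $\nu$ of mass one. Let $\gr(p,x)=\log\dist(p,x)+O(1)$ be its Green function, so that $dd^c\gr(\cdot,x)=\delta_x-\nu$. Put $\vartheta_j=\sum_x\langle\omega_j,\lambda_x\rangle\gr(\cdot,x)$. Then $\|b\|=|b|e^{\vartheta_j}$ is a smooth metric on $L_j$ with curvature $d_j\nu$. If $e$ is a section of a fixed tensor product of the $L_j$ with zeros $z_i$, then
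\begin{equation}\label{EqProduct}
\|e(p)\|\asymp\sup\|e\|\cdot\prod_i\dist(p,z_i).
\end{equation}

Put $u_j=\max_w|y^{w\omega_j}|\ge1$. The power sum $P_{jk}=\sum_wy^{kw\omega_j}$ is a linear combination of monomials $\prod\chi_i^{n_i}$ with $\sum n_i\omega_i\le k\omega_j$. So it is a holomorphic section of $L_j^k$, and $u_j\asymp\max_{k\le|W|}|P_{jk}|^{1/k}$. Define
\[
R_j=\sup_Xu_je^{\vartheta_j},\qquad\varphi_j=\frac{u_je^{\vartheta_j}}{R_j}\le1,\qquad R=\prod_jR_j,\qquad I=\int_X\prod_j\varphi_j^{-2}\,\nu\ \ge1 .
\]
Then $R_j\gtrsim1$ and $1+\|a\|\lesssim R\lesssim(1+\|a\|)^C$.

Let $\Xi$ be the set of nonzero weights of the form $w\omega_j-w'\omega_j$. It is $W$-stable and contains the roots. We use the metrics
\begin{align*}
|b|_1^2&=\sum_j\frac{\|b_j\|^2}{R_j^2},&|b|_2^2&=\sum_j\frac{|b_j|^2}{u_j^2}=\sum_j\frac{\|b_j\|^2}{R_j^2\varphi_j^2},\\
|b|_3^2&=|\sigma(b)|^2,&|b|_4^2&=\sum_{\mu\in\Xi}\Big(1+\frac1{|1-y^\mu|}\Big)|\mu(\sigma(b))|^2 .
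\end{align*}
We have $|b|_1\le|b|_2\lesssim|b|_3\lesssim|b|_4$. The determinant of the third metric relative to the first is a constant times $R^2/\|\Delta\|$. Therefore
\begin{equation}\label{EqDelta}
\|\Delta\|\lesssim R^2\prod_j\varphi_j^2,\qquad|b|_3^2\lesssim R^2\|\Delta\|^{-1}|b|_1^2 .
\end{equation}

The next lemma says that whenever $|b|_3$ is much larger than $|b|_2$, it is much smaller than $|b|_4$.

\begin{lem}\label{LemInterp}
Let $n_G=|W|2^{|W|}$. Then $|b|_3\lesssim\eps^{-n_G}|b|_2+\eps|b|_4$ for all $0<\eps\le1$.
\end{lem}

\begin{proof}
We may assume that $\eps\le\frac12$. Choose $y$ so that $|y^{\omega_i}|=u_i$ for all $i$. Fix $j$, and put $\xi_w=y^{w\omega_j-\omega_j}$ and $\sigma_w=(w\omega_j)(\sigma(b))$. Thus $|\xi_w|\le1$ and $\xi_1=1$. Differentiating the expression of $P_{jk}$ through the $\chi_i$ gives
\begin{equation}\label{EqPower}
\Big|\sum_w\xi_w^k\sigma_w\Big|\lesssim|b|_2,\qquad1\le k\le|W| .
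\end{equation}
By the pigeonhole principle there is $\eps'=\eps^{2^i}$, with $0\le i<|W|$, such that no $|\xi_w-1|$ lies in $(\eps'^2,\eps']$. Let $J=\{w:|\xi_w-1|\le\eps'^2\}$. The polynomial
\[
f(\xi)=\xi\prod_{w\notin J}\frac{\xi-\xi_w}{1-\xi_w}
\]
has no constant term, degree at most $|W|$, and coefficients $O(\eps'^{-|W|})$. It vanishes at $\xi_w$ for $w\notin J$, and $f(\xi_w)=1+O(\eps')$ for $w\in J$. For $w\in J$ we also have $|\sigma_w-\sigma_1|\le|1-\xi_w|^{1/2}|b|_4\le\eps'|b|_4$. Applying \eqref{EqPower} to $\sum f(\xi_w)\sigma_w$, we obtain
\[
|\omega_j(\sigma(b))|=|\sigma_1|\lesssim\eps'^{-|W|}|b|_2+\eps'|b|_4 .
\]
The weights $\omega_j$ span $\ft^*$, so the lemma follows.
\end{proof}

For $\beta\in H^0(V\otimes K_X)$ and $i=1,2,3$, put $\cN_i(\beta)=\int_X|\beta|_i^2$. Let $\cG_i$ be the Gram determinant of $\cN_i$, so that $\cG_3=\cG$. Note that $|\beta|_1^2\lesssim\cN_1(\beta)\nu$ pointwise.

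The sections of $\bigotimes L_j^2$ with a multiple zero form a hypersurface. Let $\operatorname{Disc}(a)$ be its equation evaluated at $\Delta(a)$. This is a nonzero polynomial on $A$ by Bertini's theorem: $V$ separates $1$-jets, the discriminant is reduced, and it does not vanish identically on the fibers over $\supp D$. Put
\[
\hgt(a)=2+\|a\|+|\operatorname{Disc}(a)|^{-1}.
\]
We fix $\Lambda\ge2$ and consider $a$ with $\hgt(a)\le\Lambda$.

The distance from $\Delta(a)$ to the hypersurface is $\gtrsim\Lambda^{-C}$. Hence the derivative of $\Delta(a)$ at each of its zeros is $\gtrsim\Lambda^{-C}$. By \eqref{EqProduct}, $\|\Delta(p)\|\gtrsim\Lambda^{-C}\dist(p,\dv\Delta)$. So by \eqref{EqDelta} the integral of $|\beta|_3^2$ over any disc of radius $\varrho$ is $\lesssim\Lambda^C\varrho\,\cN_1(\beta)$. Call a disc \emph{tiny} if its radius is $\Lambda^{-C_0}$. For $C_0$ large we conclude:
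\begin{equation}\label{EqTiny}
\text{a bounded number of tiny discs carry at most half of $\cN_2(\beta)$ and of $\cN_3(\beta)$.}
\end{equation}

\subsection{Sections with prescribed values}

Let $m=|W|!$. There are sections $e_j\in H^0(L_j^m)$, depending on $a$, such that
\begin{equation}\label{EqE}
\|e_j\|^{1/m}\lesssim\varphi_j,\qquad\sup\|e_j\|\asymp1,\qquad\int_X\|e_j\|^{-2/m}\nu\lesssim I .
\end{equation}
To see this, take $e_j=R_j^{-m}\sum_{k\le|W|}c_kP_{jk}^{m/k}$, where $c$ is a random unit vector. The first property always holds. The second holds with probability at least $2/3$, as one sees at a point where $\varphi_j\ge1/2$. Since $m\ge2$, the mean of $\|e_j(p)\|^{-2/m}$ is $\asymp\varphi_j(p)^{-2}$. So the third holds with probability at least $2/3$ by Markov's inequality.

\begin{lem}\label{LemExt}
Let $Q'$ be a set of $B<d$ points. Suppose that they are the centers of disjoint discs of a fixed radius containing no zeros of $e_1,\dots,e_r$. Then there is a linear map extending each $v\in(V\otimes K_X)|_{Q'}$ to a global section $\beta$ with
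\[
\cN_2(\beta)\lesssim I^{(m+1)(B+1)/d}\,(\log\Lambda)\,|v|_1^2 .
\]
\end{lem}

\begin{proof}
We treat one summand $L_j$, and write $e=e_j$ and $\eps=(B+1)/d_j$. H\"ormander's theorem \cite{De} says that if $L$ has a singular metric with curvature at least $\nu$, then every square-integrable $L$-valued $(1,1)$-form $f$ equals $\bar\partial u$ with $\|u\|_{L^2}\lesssim\|f\|_{L^2}$. The metric
\[
\|\cdot\|^2\,\|e\|^{-2(1-\eps)/m}\prod_{p\in Q'}\exp(-2\gr(\cdot,p))
\]
has curvature at least $(\eps d_j-B)\nu=\nu$. Extend $v$ by cutoff functions supported in the discs of half the radius, where $\|e\|\asymp1$ by \eqref{EqProduct}. Correct this extension using H\"ormander's theorem. The correction vanishes on $Q'$, because the weight is not integrable there. We get a holomorphic extension with
\[
\int_X\|\beta\|^2\|e\|^{-2(1-\eps)/m}\lesssim\|v\|^2 .
\]

It remains to remove $\eps$. For $p\in X$ let $\varrho_1\le\varrho_2\le\cdots$ be the distances from $p$ to the zeros of $e$. Put $\varrho=\varrho_{m+1}$ and $\mathsf M=\prod_i\max(\varrho,\varrho_i)$. On a disc of radius $\asymp\varrho$ around $p$ we have $\|e\|\lesssim\mathsf M$. Also $\mathsf M\lesssim\varrho^{m+1}$. Hence \eqref{EqE} gives
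\[
I\gtrsim\varrho^2\,\mathsf M^{-2/m}\gtrsim(\mathsf M^{-2/m})^{1/(m+1)} .
\]
The mean value inequality on the same disc gives $\|\beta(p)\|^2\lesssim\varrho^{-2}\mathsf M^{2(1-\eps)/m}\|v\|^2$. By \eqref{EqProduct}, $\|e(p)\|\gtrsim\mathsf M(\varrho_1/\varrho)^m$. Therefore
\[
\|\beta(p)\|^2\varphi_j(p)^{-2}\lesssim\mathsf M^{-2\eps/m}\varrho_1^{-2}\|v\|^2\lesssim I^{(m+1)\eps}\varrho_1^{-2}\|v\|^2 .
\]
The integral of $\varrho_1^{-2}$ outside the tiny discs around the zeros of $e$ is $\lesssim\log\Lambda$. Now divide by $R_j^2$ and use \eqref{EqTiny}.
\end{proof}

\subsection{Adding a moving point}

Fix a point $t^*\notin S\cup\supp D$. Let $X^*$ be the complement of a small neighborhood of $S\cup\{t^*\}$, whose closure does not meet $\supp D$. For $t\in X^*$ put
\[
\Sigma=S\cup\{t^*,t\},\qquad q=\deg K_X(\Sigma)=2g+|S|\ge3,\qquad\ell=4rqn_G .
\]
The linear system $|K_X(\Sigma)|$ has no base points. Choose in it a family $\mathcal Q$ of $\ell+1+m\sum d_j$ reduced divisors, disjoint from each other and from $\Sigma$. Choose disjoint discs around their points. For $Q\in\mathcal Q$ let $\eta_Q$ be a $1$-form with divisor $Q-\Sigma$. These choices can be made continuously in $t$ on each member of a finite cover of the compact set $X^*$. So our constants will not depend on $t$.

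Let $X'$ be the complement of the tiny discs around $\Sigma\cup\supp D$, and put $\cN_4(\beta)=\int_{X'}|\beta|_4^2$. Let $\cG_i^Q$ be the Gram determinant of $\cN_i$ on the subspace
\[
H^0(V\otimes K_X(-Q))=\eta_Q\,H^0(V(-\Sigma)).
\]
We set $\cG_4^Q=\infty$ if $\cN_4$ takes the value $\infty$ there. Define
\[
\Pi=\cG_3/\cG_2\gtrsim1,\qquad\Psi_t(a)=\sum_{Q\in\mathcal Q}\cG_4^Q\prod_{p\in\Sigma}\|\Delta(p)\|^{-1}.
\]

\begin{prop}\label{PropKey}
Let $B=(\ell+1)q$, and suppose that $d\ge8rq(m+1)(B+1)$. Then for some $c>0$ and all $a$ with $\hgt(a)\le\Lambda$,
\[
\Phi(a)\,(\Pi RI)^c\lesssim(\log\Lambda)^C\int_{X^*}\Psi_t(a)\,\nu(t).
\]
\end{prop}

\begin{proof}
Put $\mathcal E=I^{(m+1)(B+1)/d}\log\Lambda$, so that $\mathcal E^{2rq}\le I^{1/4}(\log\Lambda)^{2rq}$. Fix $t$.

\emph{Choice of $Q$.} The sections $e_j$ have $m\sum d_j$ zeros in total. So there are $\ell+1$ divisors in $\mathcal Q$ whose discs contain none of them. Apply Lemma~\ref{LemExt} to the union $Q'$ of these divisors.

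Let $s_1\ge s_2\ge\cdots$ be the eigenvalues of $\cN_3$ relative to $\cN_2$. They are all $\gtrsim1$ and their product is $\Pi$, so $s_{\ell+1}\lesssim\Pi^{1/\ell}$. Thus $\cN_3\lesssim\Pi^{1/\ell}\cN_2$ on a subspace of codimension $\ell$. The vectors $v$ whose extension lies in this subspace are cut out by at most $\ell$ independent linear equations.

Write these equations in $|\cdot|_1$-orthonormal coordinates, each attached to a point of $Q'$, and choose a maximal minor of largest modulus. By Cramer's rule, the coordinates outside this minor can be prescribed freely, and the remaining ones are bounded by a constant times them. One of our $\ell+1$ divisors, say $Q$, involves none of the coordinates of the minor. Hence every $v\in(V\otimes K_X)|_Q$ extends to a section with $\cN_3\lesssim\Pi^{1/\ell}\mathcal E|v|_1^2$. On the other hand, every extension has $\cN_2\ge\cN_1\gtrsim|v|_1^2$.

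A Gram determinant is the product of the determinants of the form on a subspace and of the quotient form. The determinant of $|v|_1^2$ on $(V\otimes K_X)|_Q$ is $\asymp R^{-2q}$. Therefore
\begin{equation}\label{EqQuot}
\cG_3\lesssim\cG_3^QR^{-2q}(\Pi^{1/\ell}\mathcal E)^{rq},\qquad\cG_2\gtrsim\cG_2^QR^{-2q}.
\end{equation}
In particular, $\Pi\lesssim\Pi^Q(\Pi^{1/\ell}\mathcal E)^{rq}$, where $\Pi^Q=\cG_3^Q/\cG_2^Q$.

\emph{Passing to the fourth metric.} By Lemma~\ref{LemInterp} and \eqref{EqTiny}, we have $\cN_3\lesssim\cN_4$ and $\cN_3\lesssim\eps^{-2n_G}\cN_2+\eps^2\cN_4$. Suppose that $\cN_3(\beta)\ge s\,\cN_2(\beta)$ with $s$ large. Taking $\eps^{-2n_G}$ to be a small multiple of $s$, we get $\cN_4(\beta)\gtrsim s^{1/n_G}\cN_3(\beta)$. The same holds trivially for bounded $s$. By the min-max principle, the $i$-th eigenvalue of $\cN_4$ relative to $\cN_3$ on our subspace dominates the $1/n_G$-th power of the $i$-th eigenvalue of $\cN_3$ relative to $\cN_2$. Hence
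\[
\cG_4^Q\gtrsim\cG_3^Q\,(\Pi^Q)^{1/n_G}.
\]
Together with \eqref{EqQuot} this gives $\cG_3\Pi^{1/n_G}\lesssim\cG_4^QR^{-2q}(\Pi^{1/\ell}\mathcal E)^{2rq}$. By the choice of $\ell$,
\[
\cG_3\,\Pi^{1/(2n_G)}R^{2q}\lesssim\mathcal E^{2rq}\,\cG_4^Q .
\]

\emph{Averaging over $t$.} Multiply by $\prod_{p\in\Sigma}\|\Delta(p)\|^{-1}$, and use the first inequality of \eqref{EqDelta} at $t$ and $t^*$. Since $2q-4\ge2$, we get
\[
\Phi\,\Pi^{1/(2n_G)}R^2\prod_j\varphi_j(t)^{-2}\lesssim I^{1/4}(\log\Lambda)^{2rq}\,\Psi_t .
\]
Let $I^*=\int_{X^*}\prod_j\varphi_j^{-2}\nu$, so that $I^*\gtrsim1$. Outside $X^*$ we have $\varphi_j\gtrsim R_j^{-1}$, whence $I\lesssim R^2I^*$. So $I^*\gtrsim(I^*)^{1/2}\gtrsim I^{1/2}/R$. Integrating over $t$, we obtain
\[
\Phi\,\Pi^{1/(2n_G)}R\,I^{1/4}\lesssim(\log\Lambda)^{2rq}\int_{X^*}\Psi_t\,\nu(t).\qedhere
\]
\end{proof}

\subsection{Comparison with Haar measure}

\begin{lem}\label{LemHaar}
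We have $\int_{\hgt(a)\le\Lambda}\int_{X^*}\Psi_t(a)\,\nu(t)\,da\lesssim(\log\Lambda)^C$.
\end{lem}

\begin{proof}
Fix $t\notin\supp D$ and $Q$. Let $b_1,\dots,b_n$ be a basis of $H^0(V(-\Sigma))$, and put $h(\xi)=1+|1-\xi|^{-1}$. By Gram's formula,
\[
\cG_4^Q=\frac1{n!}\sum_{\mu_1,\dots,\mu_n\in\Xi}\int_{(X')^n}\big|\det\big(\mu_k(\sigma(b_l(p_k)))\big)_{k,l}\big|^2\prod_kh\big(y(p_k)^{\mu_k}\big)\,|\eta_Q(p_k)|^2 .
\]
Fix the $p_k$ and $\mu_k$, and consider the multivalued algebraic map
\[
A\to(\C^\times)^n\times T^\Sigma,\qquad a\mapsto\Big(\big(y(p_k)^{\mu_k}\big)_k,\ \big(y(p)\big)_{p\in\Sigma}\Big).
\]
The evaluation map $A\to V|_\Sigma$ is onto, with kernel $H^0(V(-\Sigma))$. So the Jacobian matrix is block triangular. One block is the matrix in Gram's formula, and the others are inverses of $d\chi$. Hence the measure $|\det(\cdots)|^2\prod_{p\in\Sigma}\|\Delta(p)\|^{-1}da$ is, up to a bounded factor, the pullback of Haar measure.

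By B\'ezout's theorem, the number of isolated preimages of a point is bounded independently of the $p_k$ and $t$. So the integral over $a$ is at most a constant times the integral of $\prod h(\xi_k)$ over the image.

Since $u_j\le R_je^{-\vartheta_j}$, we have $\big|\log|y(p)|\big|\lesssim\log\Lambda+|\log\dist(p,\supp D)|$. The function $h$ is locally integrable, and it is bounded away from $\xi=1$. So the integral over the image is
\[
\lesssim(\log\Lambda)^C\big(1+|\log\dist(t,\supp D)|\big)^r .
\]
This bound is integrable in $t$. Finally, $\eta_Q$ has simple poles, so $\int_{X'}|\eta_Q|^2\lesssim\log\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{ThrConv}]
The bound on $d$ in Proposition~\ref{PropKey} is at most $C'_G(g+|S|)^3$. Let $\kappa>0$ be small. We split $A$ into two parts.

First consider the part where $\Pi RI\ge\hgt(a)^\kappa$. By Proposition~\ref{PropKey} and Lemma~\ref{LemHaar}, its intersection with the shell $\Lambda/2\le\hgt(a)\le\Lambda$ contributes $\lesssim\Lambda^{-c\kappa}(\log\Lambda)^C$. This is summable over $\Lambda=2^k$.

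On the remaining part we use a crude bound. Since $\cN_2\lesssim I\cN_1$ and $\cG_1\lesssim1$, we have $\cG_3\lesssim\Pi I^C$. Also $1+\|a\|\lesssim R$. So for any $C_1$ there is $C_2$, independent of $\kappa$, such that on this part
\[
\Phi(a)\lesssim\hgt(a)^{C_2\kappa}(1+\|a\|)^{-C_1}\prod_{t\in S}|\Delta(a(t))|^{-1}.
\]
The map $A\to V|_S$ is onto. The pullback to $T$ of $|\Delta|^{-1-\eps}$ times Lebesgue measure on $\C^r$ is $|\Delta|^{-\eps}$ times Haar measure. So for small $\eps>0$ the function $|\Delta|^{-1-\eps}$ is locally integrable, with integrals over balls of polynomial growth. The same is true of $|\operatorname{Disc}|^{-\eps}$. By H\"older's inequality, the right-hand side is integrable once $C_1$ is large and $\kappa$ is then taken small.
\end{proof}

\section{Properties of Hecke operators}

\subsection{Finiteness does not depend on the local field}

The following observation is standard in the theory of local zeta functions \cite{Ig}.

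\begin{lem}\label{LemTransfer}
Let $k$ be a field embedded both in $F$ and in $\C$. Let $f\colon M\to\mathcal B$ be a morphism of smooth $k$-varieties, and let $\Omega$ be a nowhere vanishing section of $K_M^2$. If $f_*|\Omega|_\C^{1/2}$ is locally finite on $\mathcal B(\C)$, then $f_*|\Omega|_F^{1/2}$ is locally finite on $\mathcal B(F)$.
\end{lem}

\begin{proof}
By Hironaka's theorem, $M$ is open and dense in a smooth variety, proper over $\mathcal B$, whose boundary is a divisor with strict normal crossings. Over any local field, $|z|_F^{n/2}$ is locally integrable exactly when $n>-2$. The hypothesis therefore says that $\Omega$ has order greater than $-2$ along every boundary component. This implies the conclusion.
\end{proof}

\subsection{Hecke operators are Hilbert--Schmidt}

We take $N=C_G(g+|S|)^3$, with $C_G$ so large that Section~3 and Theorem~\ref{ThrConv} apply.

\begin{thr}\label{ThrMain}
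Let $F$ be a local field of characteristic zero, $G$ a split adjoint simple group, and $2g-2+|S|>0$.
\begin{enumerate}
\item If $|D|\ge N$, then $H_D$ is Hilbert--Schmidt.
\item Fix dominant coweights $\lambda_1,\dots,\lambda_n$ with $\sum_{i,j}\langle\alpha_j,\lambda_i\rangle\ge N$. Then the Hilbert--Schmidt norm of $H_{\lambda_1}(x_1)\cdots H_{\lambda_n}(x_n)$ is locally square-integrable on $(X\setminus S)^n(F)$. Hence the average of these operators against any bounded compactly supported density is Hilbert--Schmidt.
\item If $D=D_1+D_2$ with $D_1,D_2$ Galois-invariant and $|D_1|,|D_2|\ge N$, then $H_D$ is of trace class, and \eqref{EqTrace} holds with a convergent integral.
\item For every $D\ne0$ and every integer $n\ge N/|D|$, the operator $H_D$ is normal and lies in the Schatten class of exponent $2n$. In particular, its $k$-th eigenvalue in order of decreasing modulus is $O(k^{-1/(2n)})$.
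\end{enumerate}
\end{thr}

\begin{proof}
Let $D$ be as in (3). All the data are defined over a finitely generated subfield of $F$, which we embed in $\C$. By Theorem~\ref{ThrVolume}, Lemma~\ref{LemPrym} and Theorem~\ref{ThrConv}, the volume of $M_D(\C)$ is finite. By Lemma~\ref{LemTransfer}, with $\mathcal B$ a point, so is the volume of $M_D(F)$.

Now let $|D|\ge N$. Since $\cK_{D^*}(E',E)=\cK_D(E,E')$, Proposition~\ref{PropClosed} shows that $\iint\cK_D^2$ is the volume of $M_{D+D^*}(F)$. This proves (1).

For (2), let the points vary in an open set on which $\eta$ has no zeros or poles. The varieties $M_{D+D^*}$ form a family over a dense open subset of the configuration space. Multiplying $\Omega$ by $\prod\eta(x_i)^2$ gives a section of the square of the canonical bundle of the total space. The constant in Lemma~\ref{LemPrym} can be chosen uniformly on a dense open subset of the family. The normalization $\Omega_V$ depends only on $V$ and on $\mathbf v$ at $\dv\eta$, so it stays bounded when points collide. By Theorem~\ref{ThrConv}, the complex volumes of the fibers are locally essentially bounded. Lemma~\ref{LemTransfer} now gives local integrability over $F$. The statement on averages follows from the triangle inequality.

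In (3), $H_D$ is a product of two Hilbert--Schmidt operators. So it is of trace class, with trace $\iint\cK_{D_1}(E,E')\cK_{D_2}(E',E)$. Proposition~\ref{PropClosed} and Theorem~\ref{ThrVolume} give \eqref{EqTrace}.

For (4), let $f\ge0$. Tonelli's theorem gives $\|H_Df\|^2=(H_{D+D^*}f,f)$. So $H_D$ is bounded if $H_{D+D^*}$ is. Since $|D+D^*|=2|D|$, repeating this step reduces boundedness to (1). The adjoint $H_{D^*}$ commutes with $H_D$, so $H_D$ is normal. Finally, $H_D^n=H_{nD}$ is Hilbert--Schmidt by (1).
\end{proof}

The operators $H_D$ commute. So in (3) the left-hand side of \eqref{EqTrace} is the absolutely convergent sum of the eigenvalues of $H_D$ over the joint Hecke spectrum, counted with multiplicity.

\begin{rem}
Let $G'$ be a split simple group with adjoint group $G$. A dense open subset $Y'$ of its coarse moduli space is finite \'etale over a union of components of $Y$. Its Hecke correspondence is open and closed in the pullback of $Z_D$ to $Y'\times Y'$. So its kernel is bounded by the pullback of $\cK_D$. Hence parts (1), (2), (4) and the trace class property hold for $G'$ as well.
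\end{rem}

\begin{rem}
The factor at $t\in S$ in \eqref{EqTrace} has a representation-theoretic meaning. Summing $|\Delta(a(t))|_F^{-1/2}$ over the rational Borel subgroups containing $\phi(t)$ gives the value at $\phi(t)$ of the Harish-Chandra character of $L^2$ of the flag variety. This is the representation to which Harish-Chandra's theorem is applied in \cite{EFK3} and \cite{Kl}.
\end{rem}

\end{document}
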